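\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\ccl}[1]{\mathbf{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title{On the space complexity of shortest paths, flows\\ and matchings in planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that exact distances in a directed planar graph with polynomially
bounded integer weights, possibly negative, can be computed deterministically
in space $O(\log^{13/7}n)$. The same bound follows for bipartite planar perfect
matching and for planar maximum flow with polynomially bounded capacities. This
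improves on the bound $O(\log^2 n)$ given by Savitch's theorem.
\end{abstract}

\section{Introduction}

\subsection{Foreword.}
Savitch proved in 1970 that paths in a directed graph can be found with
$O(\log^2 n)$ bits of memory. Whether less memory suffices is a central question
of complexity theory, and planar graphs are its most studied special case.
Planarity has led to better unambiguous algorithms and better time--space
tradeoffs, but the deterministic space bound for planar distances, flows and
matchings has remained that of Savitch. We lower the exponent for these
problems. The graph may have directed cycles, any number of sources, and edges
of negative weight.

\subsection{Background in space-bounded computation}

Our machines are deterministic, with a read-only input and a write-only output.
Only the work tape is counted. Throughout, $n$ is the number of vertices of the
input graph, and logarithms are to base $2$.

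A {\em stage} is a computation in space $O(\log n)$ whose input and output have
length $n^{O(1)}$. The implied constants will be the same for all our stages.
One stage can treat polynomially many instances of a problem, one after another.
If each stage recomputes the output bits of the preceding one whenever it needs
them, we get the following standard fact.

\begin{lem}\label{lem:compose}
A uniformly given sequence of $t$ stages can be carried out in space
$O(t\log n)$.
\end{lem}

Connected components and a spanning forest of an undirected graph can be found
in one stage \cite{Rei,NT}. So can a plane embedding of a planar graph
\cite{AM,Rei}.

\subsection{Background in planar topology}

An arc in a closed disc is {\em proper} if it is simple and meets the boundary
exactly at its two ends. A proper arc splits the disc into two closed discs. Two
proper arcs whose four ends alternate on the boundary must meet. Cutting the
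sphere along a tree with at least one edge gives a closed disc.

If $T$ is a spanning tree of a plane graph, the edges outside $T$ form a
spanning tree $T^*$ of the dual graph. Deleting an edge from $T^*$ divides the
faces into two sets. These are the two sides of the {\em fundamental cycle}
which this edge forms with $T$.

\subsection{Results}

\begin{thm}\label{thm:main}
Let $G$ be a directed planar graph with $n$ vertices and integer edge weights of
absolute value $n^{O(1)}$. In deterministic space $O(\log^{13/7}n)$ one can
decide whether $G$ has a negative cycle and, if it has none, compute all
distances in $G$, together with a shortest path for every pair at finite
distance.
\end{thm}

\begin{thm}\label{thm:flow}
The following problems can be solved in deterministic space $O(\log^{13/7}n)$:
\begin{itemize}
\item[(i)] finding a flow with prescribed supplies and demands in a directed
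planar network, or deciding that there is none;
\item[(ii)] finding a maximum $s$--$t$ flow and a minimum $s$--$t$ cut in a
directed planar network;
\item[(iii)] finding a perfect matching in a bipartite planar graph, or deciding
that there is none.
\end{itemize}
Here capacities, supplies and demands are integers bounded by $n^{O(1)}$.
\end{thm}

Directed planar reachability, edit distance and the longest common subsequence
of two strings are special cases of Theorem \ref{thm:main}. We do not reach
logarithmic space, and our bound on the running time, like Savitch's, is only
quasi-polynomial.

The algorithm repeatedly improves a table of approximately shortest paths by
concatenating its entries. Savitch's recursion would spend $\log n$ bits on each
midpoint of such a concatenation. We use the approximation already at hand to
find a set of only $2^{O(\log^{6/7}n)}$ {\em portals}. A nearly shortest walk
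can either be rerouted cheaply through a portal, or is confined to a much
smaller subproblem. Section \ref{sec:corner} contains the basic rerouting lemma,
Section \ref{sec:tree} proves this dichotomy, and Section \ref{sec:dist}
completes the proofs.

\subsection{Comparison with known results.}

Distances with polynomially bounded weights are computable in space
$O(\log^2 n)$ in any directed graph \cite{Sav}. Miller and Naor \cite{MN}
reduced the problems of Theorem \ref{thm:flow} to planar distances with negative
weights, so the same bound holds for them. We know of no published bound
$o(\log^2 n)$ for any of these problems on all planar graphs. See \cite{Vin} for
a survey of attempts to improve Savitch's bound for graphs on surfaces.

The closest deterministic results concern reachability in acyclic graphs with
few sources. Allender, Barrington, Chakraborty, Datta and Roy \cite{ABCDR} solve
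it in logarithmic space for planar acyclic graphs with one source. Stolee and
Vinodchandran \cite{SV} obtain space $O(\log n+\log^2m)$ for $m$ sources.

More is known in other models. Planar reachability \cite{BTV}, planar distance
\cite{TW} and bipartite planar perfect matching \cite{DGKT} lie in the
unambiguous class $\ccl{UL}$. Planar shortest paths and bipartite planar
matchings can be found in polynomial time and space $n^{1/2+\eps}$ \cite{CT}.
They can also be treated in polynomial time and logarithmic work space with the
help of a catalytic tape of length $n/2^{\Theta(\sqrt{\log n})}$ \cite{CDS}.
None of these results is known to give ordinary deterministic space
$o(\log^2 n)$.

Several ideas used below come from earlier work. Separation by fundamental
cycles is due to Lipton and Tarjan \cite{LT}, and portals on directed separator
paths to Thorup \cite{Tho}. Exchanging the tails of crossing paths is the usual
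source of the Monge property of planar distances; see \cite{FR}. Following
extreme paths, and applying Savitch's algorithm only to a small auxiliary graph,
are features of \cite{ABCDR,SV}. Exact distances are obtained from successive
approximations in \cite{Gab,KS}. Performing many squarings in one batch, to
reduce the number of nested computations, is an idea of Saks and Zhou \cite{SZ}.

\section{Rerouting paths around a corner}\label{sec:corner}

Walks are directed, and a {\em path} is a walk without repeated vertices. We
write $w(P)$ for the weight of $P$, and $P[x,y]$ for its part from $x$ to $y$.
Let $\pi$ be a function on the vertices with $\pi(y)\le\pi(x)+w(x,y)$ for every
edge $(x,y)$. The {\em slack} of a walk $P$ from $x$ to $y$ is
$$\sigma(P)=w(P)+\pi(x)-\pi(y).$$
Slack is nonnegative and additive. For two walks with the same ends, the
difference of the slacks is the difference of the weights. Our algorithms never
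know $\pi$; it is used only in the analysis.

In this section the graph is drawn without crossings in a closed disc $D$. Let
$\alpha$ and $\beta$ be disjoint paths lying on $\partial D$, both directed
clockwise or both counterclockwise. A single vertex counts as either. Let $\cQ$
be a list of paths from $\alpha$ to $\beta$ which meet $\alpha\cup\beta$ only at
their ends. Assume that $\alpha$, $\beta$ and all members of $\cQ$ have slack at
most $E$, and let $0<\eps\le E$.

\begin{lem}\label{lem:corner}
In logarithmic space one can compute a set $S$ of at most
$2^{O(\log^2(2E/\eps))}$ vertices of $\alpha$ with the following property. For
each $Q\in\cQ$ there is a walk with the same ends which visits $S$ and has slack
at most $\sigma(Q)+2\eps$. It consists of a subpath of $\alpha$, at most three
subpaths of members of $\cQ$, and a subpath of $\beta$.
\end{lem}

For members $Q_i$ of $\cQ$, let $a_i$ be the start and $b_i$ the end. For
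$x\in Q_i$, let $p_i(x)$ be the slack of the walk which follows $\alpha$ from
its first vertex to $a_i$, and then $Q_i$ to $x$. Thus $p_i$ is nondecreasing
along $Q_i$, with values in $[0,2E]$. The size of $S$ is controlled by the
following statement.

\begin{lem}\label{lem:twist}
Let $Q_1,\dots,Q_m\in\cQ$ have strictly increasing starts along $\alpha$ and
strictly increasing ends along $\beta$. Suppose that
\begin{equation}\label{eq:bad}
p_j(x)-p_l(x)>p_i(y)-p_l(y)+\eps
\end{equation}
whenever $i<j$, $l$ is any index, and $Q_l$ visits a vertex $x\in Q_j$ no later
than a vertex $y\in Q_i$. Then $m\le(21E/\eps)^{\lceil\log(2E/\eps)\rceil}$.
\end{lem}

We begin by deducing Lemma \ref{lem:corner} from it.

\begin{proof}[Proof of Lemma \ref{lem:corner}]
Given a walk $P$ from $\alpha$ to $\beta$, extend it along these paths so that
it runs from the first vertex of $\alpha$ to the last vertex of $\beta$. Let
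$c(P)$ be the weight of the extension. On $\cQ$ the values of $c$ lie in an
interval of length $3E$. Hence $\cQ$ splits into $O(E/\eps)$ groups according to
$\lfloor c/\eps\rfloor$, and it suffices to treat one group, say with values in
$[c_0,c_0+\eps)$.

A {\em splice} is a walk $P$ from $\alpha$ to $\beta$ which consists of at most
three subpaths of members of the group and has $c(P)<c_0+2\eps$. Every member is
a splice. Define paths $Q_i$ and vertices $s_i$ as follows, for as long as
possible. Among the members starting strictly after $s_{i-1}$ (among all
members, if $i=1$), let $Q_i$ be one with the earliest end. Let $s_i$ be the
latest start of a splice which ends no later than $b_i$. Only the current $s_i$
needs to be remembered, so this takes logarithmic space. Put
$S=\{s_1,\dots,s_m\}$.

For a member $Q$, take the least $i$ such that $Q$ starts no later than $s_i$.
Then $Q$ ends no earlier than $b_i$. So we can follow $\alpha$ from the start of
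$Q$ to $s_i$, take the splice defining $s_i$, and follow $\beta$ to the end of
$Q$. This walk has weight less than $w(Q)+2\eps$.

It remains to bound $m$. We have $a_i\le s_i<a_{i+1}$. Therefore
$b_i<b_{i+1}$, and for $i<j$ no splice leads from $a_j$ to $b_i$. With $l,x,y$
as in Lemma \ref{lem:twist}, the walk $P=Q_j[a_j,x]\,Q_l[x,y]\,Q_i[y,b_i]$ thus
has $c(P)\ge c_0+2\eps>c(Q_i)+\eps$. Since
$$c(P)-c(Q_i)=p_j(x)+p_l(y)-p_l(x)-p_i(y),$$
this is \eqref{eq:bad}, and Lemma \ref{lem:twist} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:twist}]
A {\em twist of range $R$} is a set of indices $i$, with subpaths
$Q_i'\subset Q_i$ and a closed disc, such that:
\begin{itemize}
\item the $Q_i'$ are proper arcs of the disc, and all their endpoints are
distinct;
\item going around the boundary in one of the two directions, one meets all the
starts in increasing order of $i$, and then all the ends in increasing order of
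$i$;
\item all values $p_i(x)$, $x\in Q_i'$, lie in one interval of length $R$.
\end{itemize}
After we thicken $D$ along the two boundary arcs complementary to
$\alpha\cup\beta$, the given paths form a twist of range $2E$.

Any two arcs $Q_i'$, $Q_j'$ of a twist, $i<j$, have a common internal vertex
$x_{ij}$. Taking $l=i$ and $x=y=x_{ij}$ in \eqref{eq:bad} gives
$p_j(x_{ij})>p_i(x_{ij})+\eps$. So a twist of range at most $\eps$ has at most
one arc. We show that a twist of range $R$ with $m\ge2$ arcs yields a twist of
range $R/2$ with
$$m'\ge\frac{m-1}{4(4E/\eps+1)}$$
arcs. Then $m\le(21E/\eps)m'$, and the lemma follows by iteration.

Let $\mu$ be the midpoint of the interval of values. For every pair $i<j$ we
have $p_i(x_{ij})\le\mu$ or $p_j(x_{ij})\ge\mu$.

Suppose the first holds for at least half of the pairs. Then for some $l$ there
are at least $(m-1)/4$ indices $i<l$ with $p_i(x_{il})\le\mu$. Stop each of
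these $Q_i'$ at its first vertex $y_i$ on $Q_l'$. On the stopped arc we have
$p_i\le\mu$. The differences $p_i(y_i)-p_l(y_i)$ lie in $[-2E,2E]$, so we can
keep a fraction at least $1/(4E/\eps+1)$ of the indices for which these
differences are within $\eps$ of each other. By \eqref{eq:bad}, if $i<j$ are
both kept, then $y_i$ strictly precedes $y_j$ on $Q_l'$. The kept arcs are
proper arcs in one of the two discs cut off by $Q_l'$. Along its boundary we
meet their starts in increasing order, then the start of $Q_l'$, and then the
$y_i$ in increasing order. This is the required twist.

Otherwise, for some $l$ there are at least $(m-1)/4$ indices $j>l$ with
$p_j(x_{lj})\ge\mu$. Take the part of each such $Q_j'$ after its last vertex
$y_j$ on $Q_l'$. On this part $p_j\ge\mu$. The same selection makes the $y_j$
increase along $Q_l'$. On the boundary of the disc containing these parts, the
$y_j$ are followed by the end of $Q_l'$ and then by the ends of the $Q_j'$ in
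increasing order. Again we have a twist of range $R/2$.
\end{proof}

\section{Concatenating paths along a tree}\label{sec:tree}

In this section $G$ is a strongly connected directed graph without negative
cycles, drawn on the sphere. Opposite edges are drawn as separate curves. Let
$K\ge12$ be the least integer with $2^{K^7}>2n$, and put
\begin{equation}\label{eq:param}
q=2^K,\qquad r=q^K=2^{K^2},\qquad k=r^K=2^{K^3},\qquad M=2^{K^6}.
\end{equation}
Thus $K^7=O(\log n)$ and $M^K>2n$. All numerical parameters below are rationals
with $O(\log n)$ bits, and ties are broken in a fixed order.

\subsection{Tables of paths}

To {\em erase the loops} of a walk, follow it, always jumping to the last
occurrence of the current vertex. This takes logarithmic space and does not
increase the weight. It turns a concatenation of $m$ paths into a path made of
at most $m$ of their subpaths.

\begin{defn}
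A {\em table} contains, for each ordered pair of vertices $(x,y)$, one path from
$x$ to $y$. A {\em piece} of the table is a subpath of one of these entries. To
{\em update} a table with a list of walks, erase their loops, and take as the
new entry for $(x,y)$ the lightest path from $x$ to $y$ among the results and
the old pieces.
\end{defn}

Fix a vertex $u$, and define slack using the distance $\pi(x)=d(u,x)$. A table
{\em $\delta$-matches} a walk if it has a piece with the same ends and with
slack at most $\delta$. This property is preserved by updates.

Let $\Sigma$ be a tree in $G$, directed away from its root $u$ and not
necessarily spanning. Write $\Sigma[x]$ for its path from $u$ to $x$. The goal
of this section is the following.

\begin{prop}\label{prop:tree}
Suppose that $\Sigma$ has at most $24M$ leaves, that $\sigma(\Sigma[x])\le E$
for all $x\in\Sigma$, and that $2^{3K^2}\eps\le E\le k^{12}\eps$. Given
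$\Sigma$, $E$, $\eps$ and a table $\cF$, in $O(K)$ stages one can update $\cF$
to a table which $2^{3K^2}\eps$-matches every walk $P$ with the following two
properties:
\begin{itemize}
\item $\sigma(P)\le\eps$;
\item $P$ is a concatenation of at most $2r$ pieces of $\cF$, each with both
ends on $\Sigma$.
\end{itemize}
\end{prop}

If $\Sigma$ is a single vertex there is nothing to prove, so assume it is not.
For a walk $P$ from $x\in\Sigma$ to $y\in\Sigma$ we have a computable substitute
for the slack, namely
\begin{equation}\label{eq:reduced}
\bar w(P)=w(\Sigma[x])+w(P)-w(\Sigma[y]),\qquad|\bar w(P)-\sigma(P)|\le E.
\end{equation}

For a set $J$ of vertices of $\Sigma$, a {\em $(J,b)$-walk} is a walk with both
ends on $\Sigma$ which is a concatenation of at most $b$ pieces of $\cF$, with
all junctions between consecutive pieces in $J$. The proof is an induction in
which either $J$ or $b$ decreases.

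\subsection{Chords and guards}

Let $B$ consist of the root, the leaves and the branching vertices of $\Sigma$.
The components of $\Sigma-B$ are $O(M)$ directed paths, which we call
{\em rails}. If $A\supset B$, the components of $\Sigma-A$ are called
{\em $A$-intervals}.

Two vertices $x,y$ are in the same {\em class} if they lie on the same rail and
$\lfloor\sigma(\Sigma[x])/\eps\rfloor=\lfloor\sigma(\Sigma[y])/\eps\rfloor$. The
part of the rail between them then has slack less than $\eps$. The algorithm
does not know the classes, but it can compute an upper bound $L\ge1$ for their
number, with $L=O(Mk^{12})=2^{O(K^6)}$.

Cut the sphere along $\Sigma$. We get a closed disc $\Delta$ with a graph drawn
in it, whose walks project to walks of $G$ with the same weight and slack. Each
rail appears twice on $\partial\Delta$: as a {\em right bank}, which has
$\Delta$ on its right, and as a {\em left bank}. Right banks are directed
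clockwise, and left banks counterclockwise.

\begin{defn}
A {\em chord} is a piece $Q$ of $\cF$ with at least one edge and with
$\bar w(Q)\le2E$, whose ends lie on rails, and which has no edge or internal
vertex in $\Sigma$. We regard it as a proper arc of $\Delta$. Its {\em type} is
$+$ if it goes from a right bank to a left bank, $-$ if it goes from a left bank
to a right bank, and $0$ otherwise.
\end{defn}

By \eqref{eq:reduced}, chords have slack at most $3E$. If $\tau$ is a chord from
$s$ to $t$, then the open clockwise arc of $\partial\Delta$ from $s$ to $t$ lies
on the left of $\tau$, and the open clockwise arc from $t$ to $s$ lies on its
right. A chord of type $\pm$ {\em opposes} $\tau$ if its endpoint on a right
bank lies on the right of $\tau$, and its endpoint on a left bank lies on the
left of $\tau$.

It may help to picture a right bank on the west and a left bank on the east,
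both directed north, with $\tau$ going from west to east. The chords between
these banks which oppose $\tau$ are those joining the south-west to the
north-east, in either direction.

We select some extreme chords of type $+$, called {\em guards}. A guard is
omitted if there is no chord to choose from.
\begin{itemize}
\item[(G1)] For each right bank $\alpha$ and left bank $\beta$, take a chord
from $\alpha$ to $\beta$ with the latest start, and one with the earliest end.
\item[(G2)] Let $z$ be a vertex of a rail with left bank $\beta$. Among the
chords of type $+$ which end on $\beta$ no later than $z$, take one whose start
comes last clockwise from $\beta$. Let $f_+(z)$ be its start.
\item[(G3)] Let $z$ be a vertex of a rail with right bank $\alpha$. Among the
chords of type $+$ which start on $\alpha$ no earlier than $z$, take one whose
end comes last clockwise from $\alpha$. Let $g_+(z)$ be its end.
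\end{itemize}
Here ``early'' and ``late'' refer to the direction of the rail. Guards of type
$-$ and the functions $f_-$, $g_-$ are defined by reflection, which exchanges
left with right and clockwise with counterclockwise. We view $f_\pm$ and $g_\pm$
as partial functions on the vertices of $\Sigma$. Let $Y$ consist of $B$ and the
endpoints of all guards (G1), of both types.

\subsection{Strips}

Fix a set $J$ of vertices of $\Sigma$. Add to $Y$ at most $M(2L+2)$ vertices,
equally spaced in a list of $J$ along the rails, so as to get a set $Z_0$ for
which every $Z_0$-interval has at most $|J|/(M(2L+2))$ vertices of $J$. For
$0\le\nu\le L$ put
$$Z_\nu^\pm=Z_0\cup f_\pm(Z_0)\cup\dots\cup f_\pm^{\nu}(Z_0),\qquad
Z=Z_L^+\cup Z_L^-.$$
We never compose $f_+$ with $f_-$, and so $|Z|\le2(L+1)|Z_0|=2^{O(K^6)}$.

A chord of type $\pm$ is {\em regular} if its endpoints are outside $Z$, and it
opposes no guard (G1) and no guard (G2) with $z\in Z$.

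\begin{lem}\label{lem:forward}
Let $0\le\nu<L$. Two regular chords of type $+$ which start in the same
$Z^+_{\nu+1}$-interval end in the same $Z^+_\nu$-interval. The same holds with
$-$ in place of $+$.
\end{lem}

\begin{proof}
Suppose not. Let the chords be $Q_1$ and $Q_2$, with starts $a_1,a_2$ on the
right bank $\alpha$ and ends $b_1,b_2$. Number them so that $b_2$ comes before
$b_1$ clockwise from $\alpha$. Let $\beta$ be the bank of $b_1$.

If $b_2\notin\beta$, take the guard (G1) from $\alpha$ to $\beta$ with the
latest start. This start is no earlier than $a_1$ and belongs to $Y$, so it is
later than both $a_1$ and $a_2$. Hence $a_2$ is on the right of the guard and
$b_2$ is on its left.

If $b_2\in\beta$, then some $z\in Z_\nu^+$ lies after $b_1$ and before $b_2$ on
the rail. The chord $Q_1$ is a candidate for the guard (G2) of $z$. So this
guard exists, and its start $s$ does not come before $a_1$ clockwise from
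$\beta$. Since $s=f_+(z)\in Z_{\nu+1}^+$, it comes after both $a_1$ and $a_2$.
If $t$ is the end of the guard, the clockwise order is $b_2,t,a_2,s$.

In both cases $Q_2$ opposes a guard, contrary to its regularity.
\end{proof}

We now define the {\em strip} of a vertex $x\in\Sigma-Z$. Let $I_0^+$ be the
$Z_L^+$-interval of $x$. Suppose that $\nu<L$, that the $Z^+_{L-\nu}$-interval
$I_\nu^+$ is defined, and that some regular chord of type $+$ starts in it. Then
let $I_{\nu+1}^+$ be the $Z^+_{L-\nu-1}$-interval containing the ends of all
such chords; it exists by Lemma \ref{lem:forward}. Define $I_\nu^-$ in the same
way. The strip of $x$ is the union of all the $I_\nu^\pm$ which are defined. The
strip of a vertex of $Z$ is empty.

The intersections of $J$ with strips are called the {\em children} of $J$. They
are computable in logarithmic space. A strip depends only on the $Z$-interval of
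$x$, and is contained in at most $2L+2$ of the $Z_0$-intervals. Thus
\begin{equation}\label{eq:children}
\text{$J$ has $2^{O(K^6)}$ children, each of size at most $|J|/M$.}
\end{equation}

\subsection{Portals}

Besides $J$, fix a second table $\cD$. A {\em segment} is a piece of $\cF$, a
piece of $\cD$, or a directed path in $\Sigma$.

Call a subpath $\Sigma[x,y]$ of a rail {\em wasteful} if $\cD$ has a piece from
$x$ to $y$ which is lighter by more than $\eps$. A wasteful path has slack
greater than $\eps$, so a rail contains at most $E/\eps$ disjoint ones. On each
rail, choose the wasteful path with the earliest end, mark this end, discard the
wasteful paths containing it, and repeat. This gives a set $H$ of $O(ME/\eps)$
vertices which meets every wasteful path. For $0\le\nu\le L$ put
$$X_0=Z\cup H,\qquad
X_\nu^\pm=X_0\cup g_\pm(X_0)\cup\dots\cup g_\pm^\nu(X_0).$$
The {\em active} guards are the guards (G1), the guards (G2) with $z\in Z$, and
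the guards (G3) with $z\in X_L^+\cup X_L^-$. Let $X$ consist of
$X_L^+\cup X_L^-$ and the endpoints of all active guards. Each $X$-interval has
a right copy and a left copy on $\partial\Delta$.

Let $Q$ and $Q'$ be chords, one of type $+$ and one of type $-$. A {\em hook} is
a path in $\Delta$ obtained by erasing the loops of a walk of one of two forms:
\begin{itemize}
\item follow $Q$ to an internal vertex shared with $Q'$, and continue along
$Q'$;
\item follow $Q$, then a directed path in the bank where $Q$ ends, and then
$Q'$.
\end{itemize}
A hook consists of at most three segments and has slack at most $7E$. If it
starts on a right bank, then it ends on a right bank and meets right banks only
at its ends. The same is true for left banks.

We apply Lemma \ref{lem:corner}, with $7E$ in place of $E$, to the following
families.
\begin{itemize}
\item[(P1)] Let $\alpha,\beta$ be copies of distinct $X$-intervals, both right
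or both left. In the disc $\Delta$, take all hooks and all chords of type $0$
from $\alpha$ to $\beta$.
\item[(P2)] Let $\tau$ be an active guard. Let $\alpha$ be a right copy of an
$X$-interval lying on the right of $\tau$, or a left copy lying on the left of
$\tau$. Then $\alpha$ and $\beta=\tau$ have the same direction on the boundary
of the part of $\Delta$ cut off by $\tau$ which contains $\alpha$. In this disc,
take all chords which start on $\alpha$ and meet $\tau$, stopped at their first
vertex on $\tau$.
\end{itemize}
The set $S$ of {\em portals} is the union of $X$ and all the resulting sets. It
consists of vertices of $\Sigma$ and is computable in $O(1)$ stages. Since
$|X|=2^{O(K^6)}$ and $\log(E/\eps)=O(K^3)$, we have
\begin{equation}\label{eq:portals}
|S|=2^{O(K^6)}.
\end{equation}

The {\em hits} of a walk are its visits to vertices of $\Sigma$. The next lemma
says that a nearly shortest walk cannot leave a strip without giving access to a
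portal.

\begin{lem}\label{lem:escape}
Let $U$ be a $(J,b)$-walk with $\sigma(U)\le\eps$ whose end lies outside the
strip of its start. Let $\delta\ge\eps$, and suppose that $\cD$
$\delta$-matches every subwalk of $U$ between two hits. Then $U$ has a
{\em detour}: a walk from a hit of $U$ to a hit of $U$, not necessarily a later
one, which visits $S$, consists of at most $11$ segments, and has slack at most
$5\delta$.
\end{lem}

\begin{proof}
Let the hits be $x_0,\dots,x_m$, and let $Q_i$ be the part of $U$ from $x_{i-1}$
to $x_i$. Assume that there is no detour. Then no hit belongs to $X$, since such
a hit would be a detour without edges. All junctions of $U$ are hits, so by
\eqref{eq:reduced} each $Q_i$ is a chord or an edge of a rail. We give type $0$
to edges of rails. We establish four claims.

\medskip\noindent
{\bf Claim 1.} {\em Two hits lie in the same $X$-interval if they belong to the
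same class, or if they are the ends of some $Q_i$ of type $0$.}

If two hits of the same class were separated by a vertex of $X$, the part of the
rail between them would be a detour. For an edge of a rail the claim is clear. A
chord $Q_i$ of type $0$ between different $X$-intervals belongs to a family
(P1), and Lemma \ref{lem:corner} turns it into a detour of at most
$1+3\cdot3+1=11$ segments.

\medskip\noindent
{\bf Claim 2.} {\em No $Q_i$ of type $\pm$ opposes an active guard. In
particular, all these $Q_i$ are regular.}

If $Q_i$ opposes $\tau$, then its ends are on different sides of $\tau$, so it
meets $\tau$. Its initial part belongs to a family (P2). Rerouting this part by
Lemma \ref{lem:corner} and continuing along $Q_i$ gives a detour.

\medskip\noindent
{\bf Claim 3.} {\em Let $i\le j$ and $\nu<L$. Suppose that $Q_i$ has type $+$,
that $Q_{j+1}$ has type $-$, and that $x_i,x_j$ lie in the same
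$X^+_{\nu+1}$-interval. Then $x_{i-1},x_{j+1}$ lie in the same
$X_\nu^+$-interval.}

Write $Q=Q_i$ and $Q'=Q_{j+1}$. In $\Delta$, the chord $Q$ goes from $a$ to $b$,
and $Q'$ goes from $b'$ to $a'$. Here $a,a'$ are on right banks, and $b,b'$ are
on one left bank $\beta$. Suppose that $a,a'$ lie in different
$X_\nu^+$-intervals, and hence in different $X$-intervals.

{\em Case 1: $a$ comes before $a'$ clockwise from $\beta$.} If $b'$ is earlier
than $b$ on the rail, the clockwise order is $b,b',a,a'$. Then $Q$ and $Q'$
meet, which gives a hook from $a$ to $a'$ of slack at most $\eps$. Otherwise
$\Sigma[b,b']$ is a directed path. It avoids $H$, so it is not wasteful. As
$\cD$ $\delta$-matches the part of $U$ from $x_i$ to $x_j$, we get
$\sigma(\Sigma[b,b'])\le\delta+\eps$. This gives a hook from $a$ to $a'$ of
slack at most $\delta+2\eps$. In either situation the hook belongs to a family
(P1), and we obtain a detour of slack at most $\delta+4\eps\le5\delta$.

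{\em Case 2: $a'$ comes before $a$ clockwise from $\beta$.} Let $\alpha$ be the
bank of $a$. If $a'\notin\alpha$, let $\tau$ be the guard (G1) from $\alpha$ to
$\beta$ with the earliest end. If $a'\in\alpha$, choose $z\in X_\nu^+$ between
$a'$ and $a$, and let $\tau$ be the guard (G3) of type $+$ for $z$. In both
situations $Q$ is a candidate for $\tau$. So $\tau$ exists, and its end $t$ does
not come before $b$ clockwise from $\alpha$. Since $t\in X_{\nu+1}^+$, it comes
after both $b$ and $b'$. If $s$ is the start of $\tau$, the clockwise order is
$s,b',t,a'$. Thus $Q'$ opposes $\tau$, contradicting Claim 2.

\medskip
Let the {\em level} of $x_i$ be the number of chords of type $+$ among
$Q_1,\dots,Q_i$, minus the number of those of type $-$.

\medskip\noindent
{\bf Claim 4.} {\em Hits of the same level lie in the same $Z$-interval.}

The walk may reverse its direction far more than $L$ times. We use the classes
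to bound the depth to which Claim 3 has to be iterated. Let $\approx_0$ be the
equivalence relation on $\{0,\dots,m\}$ generated by the pairs in Claim 1. Let
$\approx_{\nu+1}$ be generated by $\approx_\nu$ and by all pairs $(i-1,j+1)$ for
which
\begin{equation}\label{eq:rule}
i\le j,\qquad i\approx_\nu j,\qquad Q_i\text{ has type }+,\qquad
Q_{j+1}\text{ has type }-.
\end{equation}
By Claims 1 and 3 and induction on $\nu\le L$, the relation $i\approx_\nu j$
implies that $x_i,x_j$ lie in the same $X^+_{L-\nu}$-interval. The relation
$\approx_0$ has at most $L$ equivalence classes, and the sequence of relations
is constant from its first repetition on. Hence
${\approx_{L+1}}={\approx_L}$.

Suppose that $x_i,x_j$, $i\le j$, have the same level, and no hit between them
has a lower level. We show by induction on $j-i$ that $i\approx_Lj$. If
$j-i\le1$, then $i\approx_0j$. If an intermediate hit has the same level, use
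transitivity. Otherwise $Q_{i+1}$ has type $+$, $Q_j$ has type $-$, and
$i+1\approx_Lj-1$ by induction, so \eqref{eq:rule} applies. Thus $x_i,x_j$ lie
in the same $X_0$-interval, and so in the same $Z$-interval.

By reflection, the same conclusion holds if no hit between them has a higher
level. Two consecutive visits to a level are of one of these two kinds, and the
claim follows.

\medskip
To finish, assume by symmetry that $x_m$ has level $\ell\ge0$. For
$0\le i\le\ell$, let $A_i$ be the $Z$-interval containing the hits of level $i$.
For $i<\ell$, some chord of $U$ of type $+$ leads from $A_i$ to $A_{i+1}$, and
it is regular by Claim 2. By Claim 1 there are at most $L$ distinct intervals
among the $A_i$. Deleting the parts between repetitions, we get a sequence
$A_0=A_0',\dots,A'_{\ell'}=A_\ell$ with $\ell'<L$, in which a regular chord of
type $+$ leads from each term to the next. By induction, $A'_\nu$ is contained
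in the interval $I_\nu^+$ in the definition of the strip of $x_0$. Hence $x_m$
lies in this strip, a contradiction.
\end{proof}

\subsection{Searching among the portals}

\begin{lem}\label{lem:search}
Let $\eps\le\delta\le E$ and $i\ge1$. Suppose that $\cD$ $\delta$-matches every
walk of slack at most $\eps$ which is a $(J,q^{i-1})$-walk, or a $(J',q^i)$-walk
for a child $J'$ of $J$. Then in $O(1)$ stages one can update $\cD$ so that it
$32q\delta$-matches every $(J,q^i)$-walk of slack at most $\eps$. The update
does not depend on $i$ or $\delta$.
\end{lem}

\begin{proof}
Let $P$ be such a $(J,q^i)$-walk, from $x$ to $y$. Divide it into at most $q$
consecutive $(J,q^{i-1})$-walks. We count its two ends among the division
points.

Start at the first division point. Suppose that we have reached a division point
$z$ other than the last. If all hits from $z$ on lie in the strip of $z$, then
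the rest of $P$ is a $(J',q^i)$-walk for a child $J'$. We replace it by a
matching piece of $\cD$ and stop.

Otherwise let $U$ be the part of $P$ from $z$ to the first hit outside the strip
of $z$. (If $z\in Z$, this is the single vertex $z$.) All internal hits of $U$
lie in the strip, so $\cD$ $\delta$-matches all subwalks of $U$ between hits.
Lemma \ref{lem:escape} gives a detour. Go from $z$ to the start of the detour by
a matching piece, follow the detour, and go on to the end of $U$ by another
matching piece. Then go to the first division point which is after $z$ and not
before the end of $U$. The part of $P$ covered by this last move is a
$(J,q^{i-1})$-walk, so one more matching piece suffices. Now repeat.

We obtain a walk from $x$ to $y$ containing at most $q$ detours. Cut it at one
portal of each detour. There are at most $q+1\le2q$ parts. Each consists of at
most $11+3+11=25$ segments and has slack at most $13\delta$. In particular each
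has $\bar w\le14E$.

For $x',y'\in S\cup\{x,y\}$, consider the least value of $\bar w$ on walks from
$x'$ to $y'$ made of at most $25$ segments. It is computable in logarithmic
space, and it is at least $-E$. Let $\omega(x',y')$ be this value rounded up to
a multiple of $\eps$, or $\infty$ if the value exceeds $14E$. Note that
$\omega(x',x')=0$. We find a sequence $x=s_0,s_1,\dots,s_{2q}=y$ in
$S\cup\{x,y\}$ which minimizes $\sum_j\omega(s_{j-1},s_j)$. Since $\bar w$ is
additive and $\bar w-\sigma$ depends only on the ends, the corresponding walk
has slack at most $2q(13\delta+\eps)\le32q\delta$. We update $\cD$ with these
walks, for all $x,y\in\Sigma$ for which the minimum is finite.

The minimization is done by Savitch's midpoint recursion, which has depth
$\log(2q)=K+1$. At each depth we store $O(1)$ indices into $S\cup\{x,y\}$ and
$O(1)$ partial sums. An index takes $O(K^6)$ bits by \eqref{eq:portals}. A sum,
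measured in units of $\eps$, takes $O(K^3)$ bits. At the bottom, $\omega$ is
evaluated in $O(\log n)$ bits of reusable space. The total is
$O(K^7+\log n)=O(\log n)$. An optimal sequence is printed in the same space, by
finding an optimal midpoint and treating the two halves in turn.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tree}]
Give rank $K$ to the set of all vertices of $\Sigma$, and rank $p-1$ to the
children of a set of rank $p\ge1$. By \eqref{eq:children} there are
$2^{O(K^7)}=n^{O(1)}$ sets in all, and those of rank $0$ are empty. These sets
depend on $\cF$ but not on $\cD$, and we compute them first, in $O(K)$ stages.

Start with $\cD=\cF$. In one step, apply the updates of Lemma \ref{lem:search}
for all the sets $J$ at once. We claim that after $t\le2K+1$ steps, $\cD$
$(32q)^t\eps$-matches every $(J,q^i)$-walk of slack at most $\eps$, provided
that $J$ has rank $p$ and $p+i\le t$. If $p=0$ or $i=0$, the walk is a single
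piece of $\cF$. Otherwise the claim follows by induction from Lemma
\ref{lem:search}. Its condition $\delta\le E$ holds because, for $K\ge12$,
$$(32q)^{2K+1}=2^{(K+5)(2K+1)}\le2^{3K^2}.$$
Since $2r\le q^{K+1}$, the case $p=K$, $i=K+1$ proves the proposition.
\end{proof}

\section{Computing distances in less than $\log^2n$ space}\label{sec:dist}

\subsection{Preparing the graph}\label{sec:prep}

Let $W\ge1$ bound the absolute values of the weights. We may assume $n\ge3$. A
negative loop is a negative cycle, and the other loops can be deleted. Among
parallel edges keep the lightest. Join the components, and embed the underlying
simple graph. Extend it to a simple triangulation of the sphere by placing a
ring of new vertices and a central vertex in each face. Make every edge of the
triangulation available in both directions, giving weight $2nW$ to all new
directed edges.

A path or simple cycle which uses a new edge has weight greater than $nW$. So no
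negative cycle is created, finite distances between the old vertices are
preserved, and infinite ones can be recognized. All this takes $O(1)$ stages.
From now on $G$, $n$ and $W$ refer to the new graph, and we use the parameters
\eqref{eq:param}. Until the proof of Theorem \ref{thm:main} we assume that there
is no negative cycle.

We need a standard way of splitting a tree; compare \cite{GMT}.

\begin{lem}\label{lem:split}
In a tree with $s$ nodes and degrees at most $3$, one can find in logarithmic
space at most $12M$ edges whose removal leaves components of size at most
$\max(1,s/M)$.
\end{lem}

\begin{proof}
Root the tree. Mark every $m$-th node in preorder, where
$m=\lceil s/(2M)\rceil$, and then the lowest common ancestors of all pairs of
marked nodes. At most $4M$ nodes are marked. Remove the edges incident to them.
At most one marked node has its parent in a given unmarked component. So this
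component is a union of at most two intervals of the preorder, and has at most
$2(m-1)<s/M$ nodes.
\end{proof}

\subsection{Improving a table}

Let $h(x,y)$ be the least number of edges of a shortest path from $x$ to $y$. A
table is {\em $\lambda$-accurate} if, for all $x\ne y$, its entry for $(x,y)$
has weight at most
$$d(x,y)+\lambda\,(h(x,y)-1)^{12}.$$
The high power makes the entries for the parts of a shortest path much more
accurate, in total, than the entry for the whole path.

\begin{prop}\label{prop:round}
A $\lambda$-accurate table can be updated to a $\lambda/k$-accurate table in
$O(K^2)$ stages.
\end{prop}

\begin{proof}
Let $\cD_0$ be the given table. We run the procedure below on a separate copy of
$\cD_0$ for each triple $(u,v,h)$ with $2\le h<n$. At the end we keep the
lightest path found for each pair. A run with a wrong value of $h$ may violate
the hypotheses of Proposition \ref{prop:tree}. It is abandoned if it exceeds the
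bounds proved there; otherwise it is harmless, since it produces only genuine
paths. So it suffices to analyze the run with $h=h(u,v)$. Slack is defined by
$\pi=d(u,\cdot)$. Put
$$e=\lambda(h-1)^{12},\qquad E=4e,\qquad\delta_0=e/k^{11}.$$

Divide a shortest path from $u$ to $v$ with $h$ edges into at most $k$ parts,
each with at most $\lceil h/k\rceil\le1+(h-1)/k$ edges. Replace each part by the
corresponding entry of $\cD_0$. The resulting walk $P$ has
$$\sigma(P)\le k\lambda\bigl((h-1)/k\bigr)^{12}=\delta_0.$$
The algorithm does not know $P$. Our aim is to $k^{10}\delta_0$-match it.

\medskip\noindent
{\em The tree.} Update the table with all concatenations of two pieces. Let
$\tilde d(x,y)$ be the least weight of a piece of the new table from $x$ to $y$.
Call $x$ {\em relevant} if
$$\tilde d(u,x)+\tilde d(x,v)\le\tilde d(u,v)+3e.$$
Every vertex $x$ of $P$ is relevant. Indeed, suppose $x$ lies on the entry
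replacing the part from $y$ to $y'$. The entries for $(u,y)$, $(y,y')$ and
$(y',v)$ each have error at most $e$, and hence
$\tilde d(u,x)+\tilde d(x,v)\le d(u,v)+3e$. On the other hand, every relevant
$x$ satisfies
\begin{equation}\label{eq:relevant}
\tilde d(u,x)\le d(u,v)+4e-d(x,v)\le d(u,x)+E.
\end{equation}

Label each vertex $x$ by the lexicographically least pair (weight, number of
edges) of a piece from $u$ to $x$. For $x\ne u$, let the parent $x'$ of $x$ be
its predecessor on such a piece. The label of $x'$ plus $(w(x',x),1)$ is at most
the label of $x$. Summing around a cycle of parents would give a cycle of
negative weight, so there is no such cycle. We obtain a spanning tree $T$
directed away from $u$, with $w(T[x])\le\tilde d(u,x)$. Let $T'$ be the union of
the paths $T[x]$ over the relevant $x$. It contains all vertices of $P$, and by
\eqref{eq:relevant} all its paths have slack at most $E$.

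\medskip\noindent
{\em The regions.} The dual tree $T^*$ in the triangulation has fewer than $2n$
nodes, of degree at most $3$. Call it the {\em region} of rank $K$. Apply Lemma
\ref{lem:split} to each region $R$ of rank $p\ge1$. The components are the
{\em subregions} of $R$, and have rank $p-1$. This takes $O(K)$ stages. Since
$M^K>2n$, a region of rank $0$ is a single face.

For a region $R$ of positive rank, consider the edges of the triangulation which
were removed from $T^*$ in splitting $R$. Take the union of $\{u\}$ and the
paths $T[x]$ to their endpoints, and let $\Sigma_R$ be its intersection with
$T'$. This is a tree with at most $24M$ leaves, whose paths have slack at most
$E$.

A vertex is {\em interior} to $R$ if all its faces belong to $R$. A subwalk of
$P$ {\em lies in} $R$ if all its internal vertices are interior to $R$. We
observe:
\begin{itemize}
\item[$(*)$] If a subwalk of $P$ lies in $R$ and has no internal vertex on
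$\Sigma_R$, then it lies in a subregion of $R$.
\end{itemize}
Indeed, faces in different subregions are separated by the fundamental cycle of
a removed edge. A vertex common to two such faces lies on this cycle, and if it
is a vertex of $P$, then it belongs to $\Sigma_R$. So each internal vertex of
the subwalk is interior to some subregion. Consecutive vertices share a face, so
the subregion is the same for all of them.

\medskip\noindent
{\em The updates.} Put $\delta_t=2^{5K^2t}\delta_0$. At step $t=1,\dots,2K$,
apply Proposition \ref{prop:tree} to the current table and to each tree
$\Sigma_R$, with $\eps=2r\delta_{t-1}$. Update the table with all the results.
The hypotheses hold, because $E\le k^{12}\delta_0\le k^{12}\eps$ and
$$2^{3K^2}\eps\le\delta_t\le k^{10}\delta_0=e/k\le E.$$
Each step takes $O(K)$ stages.

We claim that after $t$ steps the table $\delta_t$-matches every subwalk $U$ of
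$P$ which lies in a region $R$ of rank $p$ and consists of at most $r^i$ pieces
of $\cD_0$, provided that $p+i\le t$.

If $p=0$, then $U$ has no internal vertex. So if $p=0$ or $i=0$, then $U$ is a
piece of $\cD_0$ of slack at most $\delta_0$, and the claim holds. Let
$p,i\ge1$. If $U$ avoids $\Sigma_R$, use $(*)$ and induction on $t$. Otherwise
divide $U$ into at most $r$ blocks of at most $r^{i-1}$ pieces. In each block
which meets $\Sigma_R$, select the first and the last visit to $\Sigma_R$. These
visits cut $U$ into at most $2r+1$ parts. Each part either is contained in a
block or has no internal vertex on $\Sigma_R$. By induction and $(*)$, each part
is $\delta_{t-1}$-matched before step $t$.

Replace the parts by matching pieces. All these pieces, except the first and the
last, have both ends on $\Sigma_R$. They form a walk of fewer than $2r$ pieces
and of slack at most $\eps$, which is $2^{3K^2}\eps$-matched by Proposition
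\ref{prop:tree}. To attach the first and last pieces, we end each step by
updating the table with all concatenations of three pieces. Then $U$ is matched
with slack at most
$$(2^{3K^2}\cdot2r+2)\,\delta_{t-1}\le\delta_t,$$
as claimed.

The walk $P$ itself satisfies the conditions of the claim with $p=i=K$. After
$2K$ steps we therefore have a path from $u$ to $v$ of slack at most
$\delta_{2K}=e/k$. Its weight is at most $d(u,v)+(\lambda/k)(h-1)^{12}$.
\end{proof}

We can now assemble the algorithm.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Prepare the graph as in Section \ref{sec:prep}, and suppose first that it has no
negative cycle. Start with the table whose entry for adjacent vertices is the
edge between them, and whose other entries follow a spanning tree of the
triangulation. This table is $2nW$-accurate. Apply Proposition \ref{prop:round}
until $\lambda<n^{-12}$. As the weights are integers, all entries are then
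shortest paths.

The number of applications is $O(\log n/\log k)=O(K^4)$, so there are $O(K^6)$
stages in all. Only one table is passed from each application to the next, and
so all intermediate strings are bounded by one polynomial in $n$. By Lemma
\ref{lem:compose}, the space used is
$$O(K^6\log n)=O(\log^{13/7}n).$$

For a general input, run the same algorithm, and abort if it exceeds its bounds
on space, time or output length. If it produces a table, let $\phi(x)$ be the
weight of the entry from a fixed vertex to $x$. Check that
$\phi(y)\le\phi(x)+w(x,y)$ for every edge. If there is no negative cycle, the
run completes and the check succeeds. If there is one, no function $\phi$ passes
the check.
\end{proof}

\subsection{Flows and matchings}

We use the reduction of Miller and Naor \cite{MN}, which we recall for
completeness.

\begin{proof}[Proof of Theorem \ref{thm:flow}]
For (i), treat the components separately. Assume that the network is connected
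and embedded, and that total supply equals total demand. Route the supplies to
the demands along a spanning tree, ignoring capacities and allowing negative
values. This gives, in logarithmic space, an integer function $F_0$ on the edges
with the prescribed net flow at every vertex.

Circulations in a plane graph are exactly the differences of functions $\phi$ on
the faces. So a feasible flow exists if and only if some $\phi$ satisfies
$$0\le F_0(e)+\phi(e_{\rm left})-\phi(e_{\rm right})\le c(e)$$
for all edges $e$. Here $c(e)$ is the capacity, and $e_{\rm left}$,
$e_{\rm right}$ are the faces on the two sides of $e$. Give the dual edge from
$e_{\rm left}$ to $e_{\rm right}$ the weight $F_0(e)$, and the opposite dual
edge the weight $c(e)-F_0(e)$. The system is solvable exactly when this directed
planar graph has no negative cycle. In that case the distances from any fixed
face form an integer solution. Thus (i) follows from Theorem \ref{thm:main}, and
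the flow found is integral.

For (ii), try the polynomially many possible values of the flow, reusing space,
and take the largest feasible one. The vertices reachable from $s$ in the
residual graph form a minimum cut. They are found by one more application of
Theorem \ref{thm:main}.

For (iii), direct all edges from one colour class to the other and give them
capacity $1$. Put a unit supply at each vertex of the first class and a unit
demand at each vertex of the second. The integral feasible flows are exactly the
perfect matchings, so (i) applies.
\end{proof}

\end{document}
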